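# Positivity and theta bases for Laurent phenomenon algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Laurent positivity for every Laurent phenomenon (LP) algebra having one seed whose exchange polynomials have nonnegative coefficients and satisfy an explicit coprimality condition. The rank, the degrees and the number of terms are arbitrary. The condition holds, for example, whenever the constant terms are independent variables. Such an algebra has a basis with nonnegative structure constants that contains all cluster monomials. We also prove that in every LP algebra of finite type the cluster monomials form a basis and the cluster complex is polytopal, as predicted by Lam and Pylyavskyy.

## 1. Introduction

LP algebras generalise cluster algebras by allowing arbitrary irreducible exchange polynomials. When they introduced them, Lam and Pylyavskyy made the following predictions [LP1, §1]:

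* for a suitable initial seed, the cluster variables are Laurent polynomials with positive coefficients;
* cluster monomials are linearly independent, and form a basis in finite type;
* cluster complexes of finite type are polytopal.

The word "suitable" is needed because LP mutation removes common factors. Over $\mathbb Z[y]$, the seed $F_1=1+y+x_2$, $F_2=1+y^3+x_1$ mutates to a seed with exchange polynomial $1+(1-y+y^2)x_1'$.

### Previous results

Positivity was known for several special families.

* It holds for cluster algebras, by Lee–Schiffler [LS] and Gross–Hacking–Keel–Kontsevich [GHKK], and for generalised cluster algebras, by Burcroff–Lee–Mou [BLM]. In these cases the Newton polytope of each exchange polynomial is a segment.
* Wilson constructed LP algebras from laminated surfaces [W1] and proved positivity for quasi-cluster algebras [W2].
* Graph LP algebras [LP2] have a linear seed and finite type. Glew [Gl] proved their Laurent positivity. Glew–Pylyavskyy [GP] proved positivity of their structure constants, as did Tang (see [GP]).

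Linear independence of cluster monomials was proved by Cao [Ca] for subtraction-free patterns, and by Fei [Fe] over a field. Fei constructs bases of upper LP algebras by minimising Newton polytopes; this does not control the signs of their coefficients.

In finite type, the basis property was known for cluster algebras [CK] and graph LP algebras [DTW], and so was polytopality [CFZ, DMW].

### New results

An *ordered coefficient ring* is a polynomial ring $R$ in finitely many variables, some possibly inverted, over $\mathbb Z$ or a subfield of $\mathbb R$. Let $R_+\subset R$ be the set of elements with nonnegative coefficients.

Call a seed $(x_i,F_i)_{i\in[n]}$ **strongly coprime** if, for every $I\subseteq[n]$ with $|I|\ge2$,
$$\gcd\big(F_i|_{x_I=0}: i\in I\big)\ \text{ is a unit of }\ R[x_j^{\pm1}:j\notin I].$$
Here $x_I=0$ means $x_i=0$ for all $i\in I$. Fei [Fe, §1.2] introduced this condition to characterise when the upper algebra is generated by the $x_i$ and $F_i/x_i$ with the evident relations.

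**Theorem A.** *Let $\mathcal A$ be an LP algebra over an ordered coefficient ring $R$. Suppose it has a strongly coprime seed whose exchange polynomials have coefficients in $R_+$. Then $\mathcal A$ has an $R$-basis $\mathcal B$ with the following properties.*

1. *The structure constants of $\mathcal B$ lie in $R_+$.*
2. *Every cluster monomial is a unit multiple of an element of $\mathcal B$.*
3. *Rescale the cluster variables by units so that they lie in $\mathcal B$. Then every element of $\mathcal B$ has Laurent coefficients in $R_+$ in every cluster. In particular this holds for all cluster variables and all exchange relations.*

**Corollary.** *Let $R_0$ be an ordered coefficient ring, and let $P_i\in R_0[x_j:j\ne i]$ be any polynomials with nonnegative coefficients. Then Theorem A applies to the seed $F_i=A_i+P_i$ over $R_0[A_1,\dots,A_n]$.*

Indeed, $F_i|_{x_I=0}$ is monic and linear in $A_i$ and involves no other $A_j$.

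Graph LP algebras are the case where each $P_i$ is a sum of distinct variables. Theorem A also applies to acyclic cluster algebras with invertible principal coefficients, and to seeds over $\mathbb Z$ such as $F_i=1+x_{i+1}^2+x_{i+2}^3$ with $i\in\mathbb Z/3$. Its hypothesis is sufficient but not necessary: it does not cover all cluster algebras or all surfaces.

**Theorem B.** *Let $\mathcal A$ be an LP algebra of finite type over any unique factorisation domain $R$. Consider cluster variables and cluster monomials up to units of $R$.*

1. *The algebra $\mathcal A$ equals its upper algebra, and the cluster monomials form an $R$-basis.*
2. *The cluster complex is the boundary complex of a simplicial polytope.*
3. *Suppose $R$ is an ordered coefficient ring and the cluster variables are scaled so that all exchange relations have coefficients in $R_+$. Then an element has Laurent coefficients in $R_+$ in every cluster if and only if it is an $R_+$-combination of cluster monomials.*

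Daisey [Da] showed that every LP algebra with a linear seed has finite type. Part 2 therefore proves the polytopality conjecture of [LP2] for all linear LP algebras.

### Method

We define the coefficients of the basis elements as numbers of solutions of explicit polynomial systems (§3), and then show that they multiply consistently (§4).

The idea of counting rational curves naively and recovering products from a trace is due to Keel and Yu [KY]. The wall-crossing formalism follows [GHKK]. Section 5 is modelled on the valuative independence theorem of Cheung–Magee–Mandel–Muller [CMMM]. We use none of the theorems of those papers, and prove directly what we need. Arbitrary exchange polynomials are handled by Proposition 3.4, where allowing points to collide corresponds exactly to taking the logarithm of the exchange polynomials.

## 2. LP algebras and valuations

We use the following definitions and facts from [LP1].

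A seed $t$ over a unique factorisation domain $R$ consists of algebraically independent elements $x_1,\dots,x_n$ and irreducible polynomials $F_i\in R[x_1,\dots,x_n]$. The polynomial $F_i$ does not involve $x_i$ and is not divisible by any $x_j$.

Mutation at $i$ is a reversible operation producing a seed $\mu_it$. It replaces $x_i$ by $x_i'=\hat F_i/x_i$, where $\hat F_i$ is $F_i$ divided by a monomial in the $x_j$, $j\neq i$. Seeds are determined up to units of $R$.

Put $L_t=R[x_1^{\pm1},\dots,x_n^{\pm1}]$. The algebra $\mathcal A$ is generated by all cluster variables, and the upper algebra is $\mathcal U=\bigcap_tL_t$. The Laurent phenomenon [LP1, Theorem 5.1] states that $\mathcal A\subseteq\mathcal U$. A cluster monomial is a monomial with nonnegative exponents in one cluster.

For $w\in\mathbb R^n$, the *Gauss valuation* of weight $w$ in the seed $t$ is
$$v\Big(\sum\rho_mx^m\Big)=\min\{w\cdot m:\rho_m\ne0\}.$$
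It is *generic* if its value group has rank $n$. Versions of the next lemma appear in [Ca, Fe].

**Lemma 2.1.**

(a) *The set $\mathcal V$ of Gauss valuations is independent of the seed.*

(b) *Let $f$ be a cluster monomial and $0\ne h\in\mathcal U$. If $v(h)\ge v(f)$ for all $v\in\mathcal V$, then $h\in Rf$. If $h$ is also a cluster monomial, then $h\in R^\times f$.*

*Proof.* (a) Let $v$ be Gauss in $t$. Write $h\in L_{\mu_it}$ as $\sum_kh_kx_i'^k$, with $h_k$ Laurent in the other variables. The summands have distinct degrees in $x_i$, so $v(h)=\min_k(v(h_k)+kv(x_i'))$. Thus $v$ is Gauss in $\mu_it$.

(b) Work in a seed where $f=x^a$. Every exponent $m$ of $h$ satisfies $w\cdot m\ge w\cdot a$ for all $w$, so $m=a$. Now $v(h)=v(f)$ for all $v$, and the last claim follows by exchanging $f$ and $h$. ∎

The next lemma is proved in [Fe] for algebras over a field. We include the argument to cover $\mathbb Z$.

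**Lemma 2.2.** *For a strongly coprime seed $t$ over an ordered coefficient ring, $\mathcal A=\mathcal U=R[x_i,F_i/x_i:i\in[n]]$.*

*Proof.* Let $S=R[x,Y]/(x_iY_i-F_i)_{i\in[n]}$. Take a prime $\mathfrak p\subset R[x,Y]$ containing these relations, and put $I=\{i:x_i\in\mathfrak p\}$.

Invert the $x_j$ with $j\notin I$. Then the $n$ elements $x_i$ ($i\in I$) and $Y_j-F_j/x_j$ ($j\notin I$) are part of a coordinate system. Modulo them, the remaining relations are the $F_i|_{x_I=0}$ with $i\in I$. Hence $\operatorname{ht}\mathfrak p\ge n$, and $\operatorname{ht}\mathfrak p\ge n+2$ if $|I|\ge2$.

So $S$ is Cohen–Macaulay, and the locus where two of the $x_i$ vanish has codimension at least two. Therefore $S$ is the ring of functions on the complement of this locus.

That complement is covered by the open sets $\{x_j\ne0\text{ for all }j\ne i\}$, which meet pairwise in $\operatorname{Spec}L_t$. Their rings are
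$$R[x_j^{\pm1}:j\ne i][x_i,F_i/x_i]=L_t\cap L_{\mu_it}.$$
Thus $\mathcal U\subseteq S\subseteq\mathcal A\subseteq\mathcal U$. ∎

## 3. Counting solutions

Let $K$ be the field of Hahn series over $\mathbb C$ with real exponents. It is complete and algebraically closed, with valuation $\operatorname{val}$. For $m\in\mathbb N^n$ put $|m|=\sum m_i$. For $r\in\mathbb Z^n$ put $r_i^-=\max(0,-r_i)$.

All hyperplanes are linear. A point $p\in\mathbb R^n$ is *generic* if it lies on no rational hyperplane. We use the following observation repeatedly.

**(G)** If $p$ is generic and $m\in\mathbb Z^n$, then each point of $p+\mathbb Rm$ lies on at most one rational hyperplane, and $p+\tau m$ is generic for all but countably many $\tau$.

Indeed, if a point lay on two such hyperplanes, a nonzero rational combination of their equations would vanish on $m$, and hence on $p$.

A *configuration* is a finite set $E$ of *particles*. Each particle $\alpha$ has a colour $i(\alpha)\in[n]$ and a charge $m_\alpha\in\mathbb N^n\setminus\{0\}$ with $(m_\alpha)_{i(\alpha)}=0$. The group $\operatorname{Aut}E$ consists of the permutations preserving colours and charges. Put
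$$m_E=\sum_{\alpha\in E}m_\alpha,\qquad e_{\alpha\beta}=(m_\beta)_{i(\alpha)}.$$
Note that $e_{\alpha\beta}=0$ when $\alpha$ and $\beta$ have the same colour.

Call $s\in K^E$ *admissible* if $s_\alpha\ne s_\beta$ whenever $e_{\alpha\beta}>0$. Factors and summands with $e_{\alpha\beta}=0$ are always omitted. Let $X_E$ be the affine variety of admissible $s$ with all $s_\alpha\ne0$. For $r\in\mathbb Z^n$ define
$$\Phi^r_\alpha(s)=s_\alpha^{\,r_{i(\alpha)}}\prod_{\beta\in E}(s_\alpha-s_\beta)^{e_{\alpha\beta}}.$$
For generic $p$, an *$(r,p)$-placement* of $E$ is a point $s\in X_E$ with
$$\operatorname{val}s_\alpha>0,\qquad \operatorname{val}\Phi_\alpha^r(s)=-p_{i(\alpha)}\qquad(\alpha\in E).\tag{1}$$

### Valuations of placements

**Lemma 3.1.** *For each nonempty configuration $J$ there is a finite set $\mathcal H(J)$ of rational hyperplanes with the following property. Let $s\in K^J$ be admissible, $h\in\mathbb R$ and $q\in\mathbb R^n$. Suppose that $\operatorname{val}(s_\alpha-s_\beta)>h$ for all $\alpha,\beta$, and that*
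$$q_{i(\alpha)}+\sum_{\beta\in J}e_{\alpha\beta}\big(\operatorname{val}(s_\alpha-s_\beta)-h\big)=0\qquad(\alpha\in J).\tag{2}$$
*Then some $H\in\mathcal H(J)$ contains both $q$ and $m_J$.*

*Proof.* Use induction on $|J|$. If all $s_\alpha$ coincide, then all $e_{\alpha\beta}$ vanish. The coordinate hyperplane of any colour in $J$ then works.

Otherwise let $h'=\min\operatorname{val}(s_\alpha-s_\beta)$. The relation $\operatorname{val}(s_\alpha-s_\beta)>h'$ splits $J$ into classes $J_1,\dots,J_k$ with $k\ge2$. Each class satisfies (2) with $h'$ and $q'=q+(h'-h)m_J$. So there are $H_j\in\mathcal H(J_j)$ containing $q'$ and $m_{J_j}$.

If all $H_j$ coincide, this hyperplane contains $m_J$ and $q$. If $H_1\ne H_j$ for some $j$, choose once and for all a rational hyperplane containing $(H_1\cap H_j)+\mathbb Rm_J$. Only finitely many hyperplanes arise. ∎

Let $\mathcal H_\ell$ be the finite arrangement consisting of the coordinate hyperplanes and all $\mathcal H(J)$ with $|m_J|\le\ell$. Its chambers are open convex cones.

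The *spine* of an $(r,p)$-placement is the path
$$P(h)=p+hr+\sum_{\beta\in E}\min(h,\operatorname{val}s_\beta)\,m_\beta,\qquad h\ge0.$$
It starts at $p$ with velocity $r+m_E$ and breaks at the times $\operatorname{val}s_\alpha$. All its velocities have the form $r+u$ with $0\le u\le m_E$.

**Lemma 3.2.** *Suppose $|m_E|\le\ell$.*

(a) *Each break point of the spine lies on a unique rational hyperplane. This hyperplane belongs to $\mathcal H_\ell$ and contains the change of velocity.*

(b) *For fixed $r,p,E$, the numbers $\operatorname{val}s_\alpha$ take finitely many values, and the numbers $\operatorname{val}(s_\alpha-s_\beta)$ with $e_{\alpha\beta}>0$ are bounded.*

*Proof.* Let $h$ be a break time. Split the particles with $\operatorname{val}s_\alpha=h$ into classes under the relation $\operatorname{val}(s_\alpha-s_\beta)>h$. If $J$ is such a class, $\alpha\in J$ and $\beta\notin J$, then $\operatorname{val}(s_\alpha-s_\beta)=\min(h,\operatorname{val}s_\beta)$. Hence (1) becomes (2) with $q=P(h)$. So a hyperplane of $\mathcal H_\ell$ contains $P(h)$ and $m_J$.

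Suppose the segment arriving at $P(h)$ contains a generic point, as the first segment does. By (G), $P(h)$ lies on a unique rational hyperplane $H$, and the segment is transverse to $H$. All the $m_J$ lie in $H$. So the next segment is also transverse to $H$, and it contains generic points. This proves (a) by induction.

Each break is determined by the earlier part of the path, a hyperplane of $\mathcal H_\ell$, and a subset of $E$. Hence there are finitely many possible break times. Finally, (1) bounds $\sum_\beta e_{\alpha\beta}\operatorname{val}(s_\alpha-s_\beta)$, and all its summands are positive. ∎

### The counts

We use the standard non-archimedean conservation of number; compare [Ra, Theorem 9.8].

**Lemma 3.3.** *Let $X\subseteq\mathbb A^D_K$ be affine open, with coordinate ring generated by $g_1,\dots,g_N$. Let $Y$ be the affinoid $\{\operatorname{val}g_j\ge b_j\text{ for all }j\}$, and let $B$ be a smooth connected affinoid. Let $Z\subseteq Y\times B$ be defined by $D$ analytic equations. If all points of $Z$ satisfy $\operatorname{val}g_j>b_j$ for all $j$, then the fibres of $Z\to B$ have constant finite length.*

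*Proof.* By the maximum principle, $Z$ is relatively compact in itself over $B$. So $Z\to B$ is a proper map of affinoids, hence finite [BGR, §9.6]. Thus $Z$ is empty or a complete intersection of dimension $\dim B$. It is therefore Cohen–Macaulay, and flat over the smooth space $B$. ∎

Choose $\lambda\in K^E$ with $\operatorname{val}\lambda_\alpha=-p_{i(\alpha)}$. Let $N_{r,p}(E)$ be the number of $(r,p)$-placements satisfying
$$\Phi^r_\alpha(s)=\lambda_\alpha\qquad(\alpha\in E),\tag{3}$$
counted with multiplicity. Put $N_{r,p}(\emptyset)=1$.

By Lemma 3.2(b), all $(r,p)$-placements lie strictly inside one affinoid
$$Y_E=\{\epsilon\le\operatorname{val}s_\alpha\le C;\ \ \operatorname{val}(s_\alpha-s_\beta)\le C\text{ if }e_{\alpha\beta}>0\}$$
with $\epsilon>0$. Apply Lemma 3.3, taking for $B$ the affinoid torus of allowed $\lambda$. It shows that $N_{r,p}(E)$ is finite and is the same for **every** allowed $\lambda$.

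Introduce variables $c_{i,m}$, one for each possible colour and charge, and let $\Lambda=\mathbb Z[c_{i,m}]$. Give $c_{i,m}$ multidegree $m$ and *order* $|m|$. Define $\eta_{i,m}\in\Lambda\otimes\mathbb Q$ by
$$1+\sum_mc_{i,m}z^m=\exp\Big(\sum_m\eta_{i,m}z^m\Big).\tag{4}$$
Write $\eta^E=\prod_\alpha\eta_{i(\alpha),m_\alpha}$, and define $c^E$ likewise. Summing over isomorphism classes of configurations, set
$$\vartheta_{r,p}=\sum_E\frac{N_{r,p}(E)}{|\operatorname{Aut}E|}\,\eta^E z^{r+m_E}.$$
This is $z^r$ plus terms of positive order. The coefficient of $z^m$ has multidegree $m-r$.

**Proposition 3.4.** *The coefficient of $z^m$ in $\vartheta_{r,p}$ is a polynomial in the variables $c$ with nonnegative integer coefficients. Its total degree in the variables of colour $i$ is at most $r_i^-$ if $p_i>0$, and at most $r_i^-+m_i$ if $p_i<0$.*

*Proof.* Take $\lambda_\alpha=\kappa_{i(\alpha)}$ depending only on the colour, and put
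$$g_i(\xi)=\xi^{r_i}\prod_\beta(\xi-s_\beta)^{(m_\beta)_i}-\kappa_i.$$
This Laurent polynomial in $\xi$ does not involve the positions of the particles of colour $i$. System (3) says that $g_{i(\alpha)}(s_\alpha)=0$ for all $\alpha$.

Let $N^*(E)$ be the length of the scheme of $(r,p)$-placements satisfying the stronger conditions
$$\prod_{i(\alpha)=i}(\xi-s_\alpha)\ \text{ divides }\ g_i(\xi)\qquad(i\in[n]).\tag{5}$$
We claim that
$$N_{r,p}(E)=\sum_\pi N^*(E/\pi).\tag{6}$$
Here $\pi$ runs over the partitions of $E$ into blocks of one colour. The configuration $E/\pi$ replaces each block by one particle carrying the total charge of the block.

Let $s_1,s_2,\dots$ be the positions of the particles of colour $i$. Condition (5) for this colour is the vanishing of all divided differences $g_i[s_1,\dots,s_k]$. We replace the equations $g_i(s_k)=0$ by these, one at a time. Modulo the first $k-1$ divided differences, Newton's interpolation formula gives
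$$g_i(s_k)=g_i[s_1,\dots,s_k]\prod_{j<k}(s_k-s_j).$$

The length of a zero-dimensional complete intersection is additive when one equation factors. The first factor gives the desired replacement. The factor $s_k-s_j$ gives the corresponding system with particle $k$ merged into particle $j$, because the equations of the other colours then see the sum of the two charges. Admissibility is compatible with merging, since charges are nonnegative. Processing all particles in this way produces each $\pi$ exactly once. This proves (6).

By (4), $c_{i,m}=\sum_J\eta^J/|\operatorname{Aut}J|$, summed over configurations $J$ of the single colour $i$ and total charge $m$. So (6) and the exponential formula give
$$\vartheta_{r,p}=\sum_E\frac{N^*(E)}{|\operatorname{Aut}E|}\,c^Ez^{r+m_E}.$$
The scheme (5) is pulled back along the quotient by $\operatorname{Aut}E$, a product of symmetric groups. This quotient map is finite flat of degree $|\operatorname{Aut}E|$. Hence the displayed coefficients are nonnegative integers.

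Finally, suppose $N^*(E)>0$ and put $m=r+m_E$. By (5), the number of particles of colour $i$ is at most the number of roots of positive valuation of the polynomial $\xi^{r_i^-}g_i(\xi)$. By its Newton polygon, this number is $r_i^-$ if $p_i>0$, and $r_i^-+m_i$ if $p_i<0$. ∎

**Example.** Let $n=2$, $r=(-3,-2)$ and $p_1,p_2>0$. Take one particle of colour 1 and charge $(0,2)$, and one of colour 2 and charge $(2,0)$. The equations
$$(s_1-s_2)^2=\kappa_1s_1^3=\kappa_2s_2^2$$
have two solutions of the required kind. This is the coefficient of $ab\,x_1^{-1}$ in the Kronecker cluster variable
$$\frac{(1+ax_2^2)^3+2bx_1^2(1+ax_2^2)+b^2x_1^4}{x_1^3x_2^2}.$$

## 4. Multiplication and wall-crossing

Write $\operatorname{ct}$ for the coefficient of $z^0$.

**Proposition 4.1.** *For $r^1,\dots,r^k\in\mathbb Z^n$, the element $\operatorname{ct}(\vartheta_{r^1,p}\cdots\vartheta_{r^k,p})$ is independent of the generic point $p$.*

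*Proof.* Fix distinct $\zeta_1,\dots,\zeta_k\in\mathbb C$. Let $E$ satisfy $m_E+\sum_ar^a=0$. On the variety of admissible $s$ avoiding all $\zeta_a$, define
$$\Psi_\alpha(s)=\prod_a(s_\alpha-\zeta_a)^{r^a_{i(\alpha)}}\prod_\beta(s_\alpha-s_\beta)^{e_{\alpha\beta}}.$$
Let $D(E)$ be the degree of the map $\Psi$ to $(K^\times)^E$, taken to be $0$ if $\Psi$ is not dominant. We claim that
$$D(E)=\sum_{E=E_1\sqcup\dots\sqcup E_k}\ \prod_aN_{r^a,p}(E_a).\tag{7}$$
The constant term is then $\sum_ED(E)\eta^E/|\operatorname{Aut}E|$, which does not involve $p$.

The points $\lambda$ with $\operatorname{val}\lambda_\alpha=-p_{i(\alpha)}$ are Zariski dense. Choose one whose fibre has length $D(E)$, and let $s$ lie in that fibre. Put $h=\min(0,\min_\beta\operatorname{val}s_\beta)$.

Suppose some $\alpha$ has $\operatorname{val}(s_\alpha-\zeta_a)=h$ for all $a$. Let $J=\{\beta:\operatorname{val}(s_\alpha-s_\beta)>h\}$. Since $m_E+\sum r^a=0$, the valuations of the equations indexed by $J$ give (2) with $q=p$. By Lemma 3.1 this contradicts the genericity of $p$. It follows that $h=0$, and that each $s_\alpha$ has the form $\zeta_a+\sigma_\alpha$ with $\operatorname{val}\sigma_\alpha>0$. This defines a decomposition $E=\bigsqcup E_a$.

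Fix such a decomposition. For $\alpha\in E_a$, the function $\Psi_\alpha$ is the value at $\tau=1$ of
$$\Phi_\alpha^{r^a}(\sigma|_{E_a})\prod_{b\ne a}\Big[(\zeta_a-\zeta_b+\tau\sigma_\alpha)^{r^b_{i(\alpha)}}\prod_{\beta\in E_b}\big(\zeta_a-\zeta_b+\tau(\sigma_\alpha-\sigma_\beta)\big)^{e_{\alpha\beta}}\Big].$$
For $\operatorname{val}\tau\ge0$ the brackets have valuation zero. So for every such $\tau$, a solution with all $\operatorname{val}\sigma_\alpha>0$ restricts to an $(r^a,p)$-placement of each $E_a$.

Apply Lemma 3.3 to $\prod_aY_{E_a}$, with $\tau$ in the closed unit disc. At $\tau=0$ the system decouples into systems of the form (3). This proves (7). ∎

Let $\Lambda_\ell$ be the quotient of $\Lambda$ by the monomials of order greater than $\ell$. For each generic $p$, the $\vartheta_{r,p}$ form a $\Lambda_\ell$-basis of $\Lambda_\ell[z^{\pm1}]$, because $\vartheta_{r,p}\equiv z^r$ modulo a nilpotent ideal.

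**Corollary 4.2.** *The $\Lambda_\ell$-linear map $T_{p,p'}:\vartheta_{r,p}\mapsto\vartheta_{r,p'}$ is a ring automorphism of $\Lambda_\ell[z^{\pm1}]$.*

*Proof.* Write $T=T_{p,p'}$. Proposition 4.1 with $k=2,3$ gives
$$\operatorname{ct}\big(T(fg)T(h)\big)=\operatorname{ct}(fgh)=\operatorname{ct}\big(T(f)T(g)T(h)\big).$$
The map $T$ is bijective, and the pairing $(f,g)\mapsto\operatorname{ct}(fg)$ is nondegenerate. ∎

Letting $\ell$ grow, we obtain elements $M^r_{a,b}\in\Lambda$, independent of $p$, with
$$\vartheta_{a,p}\,\vartheta_{b,p}=\sum_rM^r_{a,b}\,\vartheta_{r,p}.\tag{8}$$
The element $M_{a,b}^r$ has multidegree $r-a-b$, and $M^{a+b}_{a,b}=1$.

**Lemma 4.3.** *Let $p$ be generic, and suppose the ray $p+\mathbb R_{\ge0}m$ meets no hyperplane of $\mathcal H_\ell$. Then the following hold over $\Lambda_\ell$.*

(a) *The monomial $z^m$ does not occur in $\vartheta_{r,p}$ for $r\ne m$.*

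(b) *$M^m_{a,b}$ is the coefficient of $z^m$ in $\vartheta_{a,p}\vartheta_{b,p}$.*

*Proof.* A spine contributing to $z^m$ starts along this ray. By Lemma 3.2 it cannot break, so $E=\emptyset$. Part (b) follows from (a) and (8). ∎

**Corollary 4.4.** *The polynomial $M^r_{a,b}$ has nonnegative integer coefficients. Its degree in the variables of colour $i$ is at most $a_i^-+b_i^--r_i^-$.*

*Proof.* Take a generic point $o$ with positive coordinates, and a generic point $p=o+\tau r$ with $\tau$ large. Lemma 4.3(b) applies with $m=r$ and $\ell$ the order of $M^r_{a,b}$. We have $p_i>0$ if $r_i\ge0$, and $p_i<0$ otherwise. Now apply Proposition 3.4 to both factors. ∎

**Proposition 4.5.** *Work over $\Lambda_\ell$.*

(a) *The element $\vartheta_{r,p}$ depends only on the chamber of $\mathcal H_\ell$ containing $p$.*

(b) *Let $p_+,p_-$ lie in two chambers separated only by $H=\ker\nu$, where $\nu$ is a primitive integral form and $\nu(p_+)>0$. Then*
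$$T_{p_+,p_-}(z^m)=z^mf^{\nu(m)}\qquad(m\in\mathbb Z^n).$$
*Here $f$ is $1$ plus terms of positive order, it has nonnegative coefficients, and all its $z$-exponents lie in $H$.*

*Proof.* Call $m\in\mathbb Z^n$ *deep* in an open convex cone $V$ if $m+u\in V$ for all $u\in\mathbb N^n$ with $|u|\le\ell$. If $m$ is deep and $p\in V$, then the spines contributing to $\vartheta_{m,p}$ stay in $V$.

(a) Take for $V$ a chamber containing $p$ and $p'$. These spines cannot break, so $\vartheta_{m,p}=z^m=\vartheta_{m,p'}$ for deep $m$. The deep points generate $\mathbb Z^n$ as a group. Hence $T_{p,p'}$ is the identity.

(b) Take for $V$ the chamber of $\mathcal H_\ell\setminus\{H\}$ containing $p_\pm$, and let $m$ be deep. The spines break only on $H$, and their changes of velocity lie in $H$. So $\nu$ takes the value $\nu(m)$ on all their velocities, and hence on all exponents of $\vartheta_{m,p_\pm}$. If $\nu(m)\nu(p_\pm)\ge0$, the spines never reach $H$, and $\vartheta_{m,p_\pm}=z^m$.

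Consequently $T_{p_+,p_-}$ fixes $z^m$ for deep $m\in H$, and hence for all $m\in H\cap\mathbb Z^n$. Choose a deep $m$ with $\nu(m)=1$. Then $T_{p_+,p_-}(z^m)=\vartheta_{m,p_-}=z^mf$, and $f$ has nonnegative coefficients by Proposition 3.4. ∎

## 5. Distinct leading exponents

From now on, set all but finitely many $c_{i,m}$ equal to zero. Fix a generic $o$ with positive coordinates and write $\vartheta_r=\vartheta_{r,o}$. By Proposition 3.4, each $\vartheta_r$ has finitely many terms. Moreover, writing $\mathbf e_i$ for the standard basis vectors,
$$\vartheta_r=z^r\quad(r\in\mathbb N^n),\qquad \vartheta_{-\mathbf e_i}=z_i^{-1}\Big(1+\sum_mc_{i,m}z^m\Big).\tag{9}$$
For the second formula, the degree bound allows at most one particle, of colour $i$, and the equation $s^{-1}=\kappa_i$ has one solution. By positivity, the sums (8) are now finite.

A pair $(\gamma,w)$ of real linear forms assigns the *weight* $\gamma(d)+w(m)$ to the monomial $c^dz^m$. Call the pair *separating* if distinct Laurent monomials in $c$ and $z$ have distinct weights.

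**Theorem 5.1.** *Let $(\gamma,w_0)$ be separating and $r\ne r'$. Then the terms of least weight in $\vartheta_r$ and $\vartheta_{r'}$ have different $z$-exponents.*

*Proof.* Keep $\gamma$ fixed. For a series $G$ with nonnegative coefficients, let $\operatorname{wt}_w(G)$ be the infimum of the weights of its terms. This is additive on products of nonzero such series. Put $\varphi(r)=\operatorname{wt}_{w_0}(\vartheta_r)$.

**Step 1: a concave function.** By (8) and positivity,
$$\gamma(d)+\varphi(r)\ge\varphi(a)+\varphi(b)\quad\text{whenever $c^d$ occurs in }M^r_{a,b}.\tag{10}$$
In particular $\varphi$ is superadditive. Also $\varphi\le w_0$, with equality on $\mathbb N^n$.

Hence $\bar\varphi(a)=\lim_{N\to\infty}\varphi(Na)/N$ exists, and $\varphi\le\bar\varphi\le w_0$. The function $\bar\varphi$ is superadditive and positively homogeneous on $\mathbb Q^n$, and therefore Lipschitz. So it extends continuously to $\mathbb R^n$.

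Say that a linear form $w$ *supports at* $p$ if $w\ge\bar\varphi$ everywhere and $w(p)=\bar\varphi(p)$. The first condition is equivalent to $w\ge\varphi$ on $\mathbb Z^n$. The form $w_0$ supports at $o$.

**Step 2: slopes.** Suppose $c^dz^m$ has order at most $\ell$ and occurs in $\vartheta_{r,p}$ for $p$ in a chamber $\sigma$ of $\mathcal H_\ell$. If $Q\in\mathbb Z^n$ and $Q+m\in\sigma$, then Lemma 4.3(b) shows that $c^d$ occurs in $M^{Q+m}_{r,Q}$. By (10),
$$\varphi(Q+m)-\varphi(Q)\ge\varphi(r)-\gamma(d).$$
Sum this along the $N$-th dilate of a rational segment in $\sigma$ of direction $m$. Divide by $N$ and pass to the limit. By continuity,
$$\bar\varphi(p+\tau m)-\bar\varphi(p)\ge\tau\big(\varphi(r)-\gamma(d)\big)$$
whenever $\tau\ge0$ and both $p$ and $p+\tau m$ lie in $\bar\sigma$.

Call the term *$w$-tight* if $\gamma(d)+w(m)=\varphi(r)$. The last inequality has two consequences.

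* **(i)** If $w$ supports at a point of $\sigma$, then $\gamma(d)+w(m)\ge\varphi(r)$.
* **(ii)** If $w$ supports at $p\in\bar\sigma$ and the term is $w$-tight, then $w$ supports at every point of $(p+\mathbb R_{\ge0}m)\cap\bar\sigma$.

**Step 3: tracing back.** The theorem is the case $(p,w)=(o,w_0)$ of the following claim.

*Claim. Let $p$ be generic, let $w$ support at $p$, and let $(\gamma,w)$ be separating. If $\vartheta_{r,p}$ and $\vartheta_{r',p}$ have $w$-tight terms $c^dz^m$ and $c^{d'}z^m$, then $r=r'$.*

Use induction on the sum $\ell$ of the orders of the two terms. If $\ell=0$, then $r=m=r'$.

Otherwise move along the ray $p+\mathbb R_{\ge0}m$. By Lemma 4.3(a), one of the two terms eventually disappears. Let $q$ be the first point at which this happens. By (G), it lies on a unique rational hyperplane $\ker\nu$, which belongs to $\mathcal H_\ell$. Choose $\nu$ primitive with $k=\nu(m)>0$. By (ii), $w$ supports along the whole segment $[p,q]$.

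Apply Proposition 4.5, at every order from $\ell$ on, to the two chambers adjacent to $q$. This gives series $\vartheta_a^-$ on the side $\nu<0$ and $\vartheta_a^+$ on the side $\nu>0$, and a series $f$. All have nonnegative coefficients. Their parts of $\nu$-degree $j$ satisfy
$$(\vartheta_a^-)_j=f^j(\vartheta_a^+)_j.\tag{11}$$

Applying (i) at generic points of $[p,q]$ approaching $q$ gives $\operatorname{wt}_w(\vartheta_a^-)\ge\varphi(a)$ for all $a$. If $\nu(a)=1$, every term of $z^af$ occurs in $\vartheta_a^-$. So $\delta=\operatorname{wt}_w(f)$ is finite. Put $w'=w+\delta\nu$.

Take weights in (11), first moving $f^j$ to the other side when $j<0$. We obtain
$$\operatorname{wt}_{w'}(\vartheta_a^+)=\operatorname{wt}_w(\vartheta_a^-)\ge\varphi(a)\qquad(a\in\mathbb Z^n).\tag{12}$$
Since $z^a$ occurs in $\vartheta_a^+$, this gives $w'\ge\varphi$. As $w'(q)=w(q)$, the form $w'$ supports at $q$.

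By (11), the term $c^dz^m$ is the product of a term $c^{d_1}z^{m_1}$ of $\vartheta_r^+$, with $\nu(m_1)=k$, and $k$ terms of $f$. By (12),
$$\varphi(r)=\gamma(d)+w(m)\ \ge\ \gamma(d_1)+w(m_1)+k\delta\ =\ \gamma(d_1)+w'(m_1)\ \ge\ \varphi(r).$$
So $c^{d_1}z^{m_1}$ is $w'$-tight, and each of the $k$ terms of $f$ has weight exactly $\delta$. Because $(\gamma,w)$ is separating, they all equal the unique monomial $c^ez^u$ of weight $\delta$.

The same argument applies to $r'$. Thus $\vartheta_r^+$ and $\vartheta_{r'}^+$ have $w'$-tight terms with the same exponent $m_1=m-ku$. One of the original terms disappears at $q$, so $c^ez^u\ne1$. Hence the orders have decreased.

The pair $(\gamma,w')$ is separating. Indeed, it is $(\gamma,w)$ composed with the map of Laurent monomials that fixes the variables $c$ and sends $z^a$ to $z^a(c^ez^u)^{\nu(a)}$. This map is invertible because $\nu(u)=0$.

Finally, $\nu(m_1)>0$. So we can choose a small $\tau>0$ such that $q+\tau m_1$ is generic and lies in the chamber of $\mathcal H_\ell$ adjacent to $q$ on the positive side. By (ii), $w'$ supports at this point. The induction hypothesis gives $r=r'$. ∎

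## 6. Proof of Theorem A

The following statement needs neither irreducibility nor coprimality.

**Theorem 6.1.** *Let $R$ be an ordered coefficient ring, and let $F_i\in R_+[x_j:j\ne i]$. Then $\mathcal L=R[x_i,F_i/x_i:i\in[n]]$ has an $R$-basis $\mathcal B$ containing $1$, with structure constants in $R_+$, such that*
$$v\Big(\sum_{b\in\mathcal B}\rho_bb\Big)=\min_{\rho_b\ne0}v(b)\tag{13}$$
*for every Gauss valuation $v$ in the variables $x$.*

*Proof.* Keep the variables $c_{i,m}$ for which $x^m$ is a nonconstant monomial of $F_i$. Introduce further variables $A_1,\dots,A_n$, and put
$$\Theta_r=A^{r^-}\,\vartheta_r\big|_{c_{i,m}\mapsto c_{i,m}/A_i,\ z\mapsto x}.$$
By Proposition 3.4, $\Theta_r\in\mathbb N[A,c][x^{\pm1}]$. By Corollary 4.4,
$$\Theta_a\Theta_b=\sum_r\widetilde M^r_{a,b}\Theta_r,$$
where $\widetilde M^r_{a,b}\in\mathbb N[A,c]$ is homogeneous of total degree $|a^-|+|b^-|-|r^-|$. If $r\ne a+b$, each of its monomials involves some $c_{i,m}$.

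Suppose $r_i<0$. It follows that $\Theta_{r+\mathbf e_i}\Theta_{-\mathbf e_i}$ equals $\Theta_r$ plus a combination of elements $\Theta_a$ with $|a^-|<|r^-|$. By induction on $|r^-|$ and (9), the $\mathbb Z[A,c]$-span of the $\Theta_r$ is exactly the algebra generated by the $x_i$ and the elements
$$\Theta_{-\mathbf e_i}=\Big(A_i+\sum_mc_{i,m}x^m\Big)\Big/x_i.$$

Now specialise $A_i$ and $c_{i,m}$ to the coefficients of $F_i$. Some $A_i$ may become zero. Let $\bar\Theta_r$ be the image of $\Theta_r$, and let $\mathcal B$ be the family of nonzero $\bar\Theta_r$. It spans $\mathcal L$, and products of its members are $R_+$-combinations of its members.

Let $v$ be generic, of weight $w$. Take $r\ne r'$ with $\bar\Theta_r$ and $\bar\Theta_{r'}$ nonzero. Give very large weights to the $A_i$ that specialise to zero. Give weights very close to zero to the other $A_i$ and to the $c_{i,m}$. Choose all these weights so that, together with the entries of $w$, they are linearly independent over $\mathbb Q$.

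There is no cancellation in $R_+$. So the least term of $\Theta_r$ has the same $x$-exponent as the $v$-least term of $\bar\Theta_r$, and likewise for $r'$. Theorem 5.1, applied with the weights of the ratios $c_{i,m}/A_i$, gives $v(\bar\Theta_r)\ne v(\bar\Theta_{r'})$.

Hence $\mathcal B$ is linearly independent, and (13) holds for generic $v$. It holds for all $v$ by continuity in $w$. ∎

*Proof of Theorem A.* By Lemma 2.2, $\mathcal A=\mathcal L$. Take the basis $\mathcal B$ of Theorem 6.1. This gives part 1.

Let $f=\sum\rho_bb$ be a cluster monomial. By (13), each $b$ that occurs satisfies $v(b)\ge v(f)$ for all $v\in\mathcal V$. By Lemma 2.1, $b\in Rf$. So exactly one $b$ occurs, and $\rho_b$ is a unit. This gives part 2.

For part 3 we use the argument of Hernandez and Leclerc [HL]. Rescale the cluster variables to lie in $\mathcal B$, and fix any cluster $x$. By parts 1 and 2, for $a\in\mathbb N^n$ we have $x^a=u_ab_a$, with distinct $b_a\in\mathcal B$ and $u_a\in R^\times\cap R_+$. Note that $u_a^{-1}\in R_+$.

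Given $b\in\mathcal B$, choose $D\in\mathbb N^n$ so that $x^Db$ is a polynomial in $x$. Write
$$x^Db=\sum_{a\in\mathbb N^n}\rho_ax^a=\sum_a\rho_au_ab_a.$$
The left side is a product of basis elements. Hence $\rho_au_a\in R_+$, and so $\rho_a\in R_+$. Exchange relations are positive because they are the Laurent expansions of the products $x_ix_i'$. ∎

## 7. Proof of Theorem B

Finite type implies that there are finitely many clusters up to units. Fix a generic $v\in\mathcal V$, with value group $\Gamma\cong\mathbb Z^n$. For each seed $t$, the values $v(x_1),\dots,v(x_n)$ form a basis of $\Gamma$. Let $\sigma_t$ be the cone they span in the $n$-dimensional space $\Gamma\otimes_{\mathbb Z}\mathbb R$.

**The cones form a complete fan.** Let $f$ be a cluster monomial of $t$, and $f'$ one of $t'$, with $v(f)=v(f')$. Then the monomial $f$ occurs in the expansion of $f'$ in $t$. So $v'(f)\ge v'(f')$ for all $v'\in\mathcal V$. By Lemma 2.1, $f$ and $f'$ agree up to a unit.

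They also involve the same cluster variables. To see this, note that an element of $\mathcal U$ that is a unit of some $L_t$ has no negative exponent in $t$, because no $\hat F_j$ is a unit. A variable occurring in $f$ is a unit of $L_{t'}$, so up to $R^\times$ it is a product of variables of $t'$. Each of these factors is a unit of $L_t$, and so is in turn a nonconstant monomial of $t$ with nonnegative exponents. Hence there is exactly one factor.

It follows that $\sigma_t\cap\sigma_{t'}$ is spanned by the values of the common variables of $t$ and $t'$. So the cones and their faces form a simplicial fan that realises the cluster complex.

If $m^0$ is the $v$-least exponent of $\hat F_i$, then
$$v(x_i)+v(x_i')=\sum_{j\ne i}m_j^0\,v(x_j).\tag{14}$$
Thus every facet of every $\sigma_t$ has a cone on its other side. The fan is finite, so it is complete.

**Proof of part 1.** Distinct cluster monomials have distinct values under $v$, so they are linearly independent.

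Let $0\ne h\in\mathcal U$, and choose $t$ with $v(h)\in\sigma_t$. The $v$-least term of $h$ in $t$ is $\rho f$, with $\rho\in R$ and $f$ a cluster monomial. Deleting this term gives
$$v'(h-\rho f)\ge v'(h)\quad(v'\in\mathcal V),\qquad v(h-\rho f)>v(h).$$
So in any fixed seed, the Newton polytope of $h-\rho f$ is strictly contained in that of $h$. These are lattice polytopes, so repeating the step eventually reaches zero. Hence the cluster monomials span $\mathcal U$, and $\mathcal A=\mathcal U$.

**Proof of part 2.** A complete simplicial fan is the normal fan of a simple polytope if it carries a piecewise linear function that is strictly convex across every wall; see [CFZ]. By (14), we need a real function $\psi$ on cluster variables with
$$\psi(x_i)+\psi(x_i')>\sum_{j\ne i}m^0_j\,\psi(x_j)\tag{15}$$
for every exchange.

For each $v'\in\mathcal V$, the function $-v'$ satisfies all the weak inequalities, since $v'(\hat F_i)\le v'(x^{m^0})$. If $\hat F_i$ has at least two terms, the inequality for this exchange is strict when $v'$ has the weights opposite to those of $v$ in this seed. Summing finitely many such functions gives $\psi_0$, which satisfies (15) for all these exchanges and the weak inequality for the rest.

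In each remaining exchange $F_i\in R$, so $m^0\le0$. The constant function $1$ satisfies (15) there. Hence $\psi=\psi_0+\epsilon$ works for small $\epsilon>0$. The cluster complex is the boundary of the polar of the resulting simple polytope.

**Proof of part 3.** By Lemma 2.1, a cluster monomial $f$ of $t$ occurs in the $t$-expansion of no other cluster monomial. So the coefficient of $f$ in the basis expansion of $h$ equals its coefficient in the Laurent expansion of $h$ in $t$. This proves "only if".

Conversely, let $h$ be an $R_+$-combination of cluster monomials. Call a Laurent monomial $x^m$ of a seed $t$ *bad* if its coefficient in $h$ is not in $R_+$. We have just seen that a cluster monomial is never bad. Suppose bad monomials exist, and choose one with $g=v(x^m)$ least in $\mathbb R$. Then $g\notin\sigma_t$.

Follow the segment from a general point of $\sigma_t$ to $g$. It leaves $\sigma_t$ through a facet $i$ with $m_i<0$. The coefficient of $x^m$ in $h$ is an $R_+$-combination of coefficients of $h$ in $\mu_it$. The monomials involved have degree $-m_i$ in $x_i'$, and their $t$-expansions contain $x^m$. So their values are at most $g$.

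One of these monomials is bad, and by minimality its value is $g$. Continue along the segment. After finitely many steps we reach a cone containing $g$, where the bad monomial is a cluster monomial. This is a contradiction. ∎
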